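\documentclass{amsart}

\usepackage{amsmath,amssymb,microtype}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\cusps}{\operatorname{cusps}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dia}[1]{\langle #1\rangle}

\begin{document}
\title{Torsion In The Totally Degenerate Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p$, and consider number fields of degree $d$ in which the primes above $p$ have bounded residue degree. We show that over such fields the prime-to-$p$ torsion subgroup of every elliptic curve has size $O(d^{1+\eps})$. If the number of primes above $p$ is also bounded, then the order of a point of prime order is $O(d^{1-\delta})$ for some $\delta>0$. If $p$ is totally ramified it is $O(d^{3/4+\eps})$.
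\end{abstract}

\maketitle

\noindent
Given a number field $F$ and a prime $p$, let $n_p(F)$ be the largest norm of a prime $v\mid p$ of $F$, and let $w_p(F)$ be the least common multiple of the numbers of roots of unity in the completions $F_v$ for $v \mid p$. All constants below are effective.

\section{Introduction}

\noindent
We prove two bounds for the torsion of an arbitrary elliptic curve. They involve only the degree of the field and its behavior at one prime.

\begin{thm}\label{MAIN1}
For each $\eps>0$ there is a constant $C(\eps)$ such that for every number field $F$ of degree $d$, every prime $p$ and every elliptic curve $E_{/F}$,
\[ \#E(F)[\tors]\le C(\eps)\,w_p(F)^2\,d^{1+\eps}. \]
This remains true if $\#E(F)[\tors]$ and $w_p(F)$ are both replaced by their prime-to-$p$ parts.
\end{thm}

\begin{thm}\label{MAIN2}
For each $r\ge1$ and $\eps>0$ there is a constant $C(r,\eps)$ with the following property. Let $F$ be a number field of degree $d$ with at most $r$ primes above $p$. If an elliptic curve $E_{/F}$ has an $F$-rational point of prime order $N$, then
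\[ N\le\max\Big\{\big(1+\sqrt{n_p(F)}\big)^2,\ C(r,\eps)\,d^{\frac{3r}{3r+1}+\eps}\Big\}. \]
\end{thm}

\noindent
The prime-to-$p$ part of $w_p(F)$ is determined by the residue fields, so the second form of Theorem \ref{MAIN1} places no restriction on ramification. For fields totally ramified at a fixed prime, Theorem \ref{MAIN2} gives $N\ll d^{3/4+\eps}$. For $F=\Q(\mu_p)$ with $p$ large it gives $N\le(1+\sqrt p)^2$.

The published bounds that hold for all $E$ and $F$ are exponential in $d$ \cite{Merel96,Parent,DKSS}. The expected bound is $O(d\log\log d)$ \cite[Conjecture 1]{CCS}. Clark and Pollack \cite{CP} proved this for curves with complex multiplication, where it is sharp, and Hindry and Silverman \cite{HS} obtained $O(d\log d)$ whenever $j(E)$ is integral. Our theorems come from the opposite situation, in which $j(E)$ has a pole at every prime above $p$.

Call a point $P\in E(F)$ of order $N$ \emph{totally degenerate at $p$} if, for every $v\mid p$, the curve $E$ has split multiplicative reduction at $v$ and $P$ has order $N$ in the component group. The Mazur--Kamienny--Merel method is designed to bound such points.

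\begin{thm}[Parent {\cite[\S1]{Parent}}]
Let $[F:\Q]=d$, let $p$ be odd, and let $N$ be a prime power not divisible by $p$. If $E(F)$ has a point of order $N$ that is totally degenerate at $p$, then $N\ll d^6$.
\end{thm}

\noindent
Theorems \ref{MAIN1} and \ref{MAIN2} are consequences of the following improvement.

\begin{thm}\label{DEGEN}
Let $[F:\Q]=d$, let $p$ be any prime, and suppose that $E(F)$ has a point of order $N$ that is totally degenerate at $p$.
\begin{enumerate}
\item[(a)] We have $N\ll_\eps d^{1+\eps}$.
\item[(b)] If $N$ is prime and at most $r$ primes lie above $p$, then $N\ll_{r,\eps}d^{\frac{3r}{3r+1}+\eps}$.
\end{enumerate}
\end{thm}

\noindent
The exponent in such a result is governed by the range in which Hecke translates of the modular symbol $\{0,\infty\}$ are linearly independent modulo $p$. On $X_0(N)$, Parent's range is of size $N^{1/6}$, and VanderKam \cite{VanderKam} reached $N^{1/2-\eps}$ in characteristic $0$. We work on $X_1(N)$ and reach $N^{1-\eps}$ in every characteristic. At a single cusp and in prime level we reach $N^{4/3-\eps}$.

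Hindry and Silverman asked whether the correct upper order for curves without CM is $\sqrt{d\log\log d}$. The exponent $3/4$ above cannot be lowered past $1/2$.

\begin{prop}\label{LOWER}
Let $p$ be prime. For every large $d$ there is a field $F$ of degree $d$, totally ramified at $p$, and a non-CM curve $E_{/F}$ with an $F$-rational point of prime order $N\ge\sqrt d$.
\end{prop}

\noindent
These results fall short of the conjectured bound for all number fields. In particular, the method says nothing about $E$ at a prime of good reduction with a large residue field.

\section{Proofs of the Main Theorems}

\subsection{Degenerate Points and Fourier Coefficients}\label{sec:relation}

This subsection adapts the formal immersion argument of Mazur \cite{Mazur}, Kamienny \cite{Kamienny} and Merel \cite{Merel96}. See \cite{DKSS} for its form on $X_1(N)$, and \cite{Yap} for a recent use of $p$-adic integration on the Tate disc in this context.

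Let $N\ge5$. We take the model $X$ of $X_1(N)$ over $\Q$ that classifies elliptic curves with an embedding of $\mu_N$. It extends to a smooth curve over $\Z$ on which the cusp $\infty$ is a section with formal parameter $q$ \cite[\S9.3]{DI}. The diamond operators $\dia c$, for $c\in\Delta=(\Z/N\Z)^\times/\{\pm1\}$, are defined over $\Q$. We write $a_n(f)$ for the coefficient of $q^n$ in a modular form $f$.

Let $S_e\subset S_2(\Gamma_1(N))$ be the span of the forms $f(k\tau)$, where $k \mid N$ and $f$ is a newform of level dividing $N/k$ with $L(f,1)\ne0$. The set of these newforms is Galois stable \cite{Shimura}, so $S_e$ is the space of differentials of a quotient $J_e$ of the Jacobian $J$ of $X$, defined over $\Q$. By Kato's theorem \cite[Corollary 14.3]{Kato}, the group $J_e(\Q)$ is finite.

By an \emph{array} we mean a finitely supported family $\lambda=(\lambda_{c,n})$ of elements of $\F_p$, indexed by $c\in\Delta$ and $n\ge1$. Its \emph{order} at $c$ is the largest $n$ with $\lambda_{c,n}\neq0$, or $0$ if there is none. Its \emph{length} $|\lambda|$ is the sum of its orders. When the coefficients involved are integers, we put
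\[ \lambda(f)=\sum_{c,n}\lambda_{c,n}\,a_n(f|\dia c)\in\F_p. \]

\begin{prop}\label{RELATION}
Suppose that $[F:\Q]=d$, that at most $r$ primes lie above $p$, and that $P\in E(F)$ has order $N$ and is totally degenerate at $p$. Then there is a set $\cC\subset\Delta$ with $\#\cC\le r$, and an array $\lambda$ supported on $\cC$ with $0<|\lambda|\le2d$, such that $\lambda(f)=0$ whenever $f\in S_e$ and $f|\dia c\in\Z[[q]]$ for all $c\in\cC$.
\end{prop}

\begin{proof}
The Weil pairing with $P$ identifies $E[N]/\dia P$ with $\mu_N$, so $E/\dia P$ defines a point $x\in X(F)$. Let $v\mid p$. Under the Tate uniformization, the preimage of $\dia P$ in $F_v^\times$ is infinite cyclic, with a generator $q_v$ of positive valuation. Thus $E/\dia P\cong\Gm/q_v^{\Z}$, and the image of $E[N]$ is the standard $\mu_N$. So for some $c_v\in\Delta$, the point $x$ is the image under $\dia{c_v}$ of the point $q_v$ of the Tate disc. Let $\cC=\{c_v : v \mid p\}$.

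Let $f$ be as in the statement. Then $f\,dq/q$ is defined over $\Q$. The associated logarithm $J(\overline{\Q}_p)\to\overline{\Q}_p$ factors through $J_e$, so it vanishes on $J(\Q)$. By the N\'eron mapping property, $y\mapsto[y-\infty]$ carries the Tate disc into the formal group of the N\'eron model of $J$. On that disc the logarithm is therefore the formal primitive of $f\,dq/q$. Applying it to the rational divisor $\Tr_{F/\Q}(x)-\sum_v[F_v:\Q_p]\dia{c_v}\infty$ gives
\begin{equation}\label{eq:padic}
\sum_{c\in\cC}\sum_{n\ge1}\frac{\pi_{c,n}}{n}\,a_n(f|\dia c)=0,\qquad\text{where }\ \pi_{c,n}=\sum_{v:\,c_v=c}\Tr_{F_v/\Q_p}(q_v^n).
\end{equation}

We have $\sum_n\pi_{c,n}T^n/n=-\log R_c(T)$, where
\[ R_c(T)=\prod_{v:\,c_v=c}N_{F_v/\Q_p}(1-q_vT)\in1+pT\,\Z_p[T] \]
and $\sum_c\deg R_c=d$. Write $R_c=1+p^sA_c$, with $s\ge1$ as large as possible subject to $A_c\in\Z_p[T]$ for all $c$. Then $p^{-s}\log R_c$ lies in $\Z_p[[T]]$. Modulo $p$ it equals $A_c$, unless $p^s=2$, when it equals $A_c+A_c^2$. In either case these reductions are polynomials, not all zero, whose degrees sum to at most $2d$. Take their coefficients as the $\lambda_{c,n}$, divide \eqref{eq:padic} by $p^s$, and reduce modulo $p$.
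\end{proof}

For a prime $\ell\nmid N$, put
\[ \eta_\ell=(T_\ell-\ell-\dia\ell)(T_\ell-1-\ell\dia\ell). \]
Using $T_nT_\ell=T_{n\ell}+\ell\dia\ell T_{n/\ell}$, with the last term omitted if $\ell\nmid n$, we expand
\begin{equation}\label{eq:prime}
\Big(\sum\lambda_{c,n}\dia cT_n\Big)\eta_\ell=\sum\lambda'_{c,n}\dia cT_n.
\end{equation}
The array $\lambda'$ is supported on $\cC\cup\ell\cC\cup\ell^2\cC$. Its largest order is $\ell^2$ times the largest order of $\lambda$, and $0<|\lambda'|\le3\ell^2|\lambda|$.

\begin{lemma}\label{HOMOLOGY}
For the array $\lambda$ of Proposition \ref{RELATION} we have
\[ \sum\lambda'_{c,n}\dia cT_n\{0,\infty\}=0\quad\text{in }H_1(X,\cusps;\F_p). \]
\end{lemma}

\begin{proof}
The first factor of $\eta_\ell$ kills the cusp $\infty$ and the second kills the cusp $0$. Hence $e'=\eta_\ell\{0,\infty\}$ lies in $H_1(X,\Z)$. Let $z\colon H_1(X,\Z)\to\Z$ be linear. Cusp forms are dual to the Hecke algebra $\TT$, so there is a cusp form $f_z$ with $a_1(f_z|t)=z(te')$ for all $t\in\TT$. In particular
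\[ a_n(f_z|\dia c)=z(\dia cT_ne')\in\Z. \]

Let $\iota\in\TT\otimes\Q$ be the idempotent belonging to the newforms with $L(f,1)=0$. For each cusp form $g$, the form $g|\iota\eta_\ell$ is a combination of forms $f(k\tau)$ with $L(f,1)=0$, so its integral over $\{0,\infty\}$ is zero. Therefore $\iota e'=0$, so $f_z|\iota=0$ and $f_z\in S_e$. Proposition \ref{RELATION} now gives $\lambda(f_z)=0$ for every $z$, which is the assertion.
\end{proof}

\subsection{Independence of Modular Symbols Modulo $p$}\label{sec:symbols}

Fix a representative in $(\Z/N\Z)^\times$ of each $c\in\Delta$, choosing $1$ for the trivial class, and put
\[ L_c=\{(x,x')\in\Z^2: x\equiv cx'\!\!\pmod N\}. \]
This lattice has index $N$ in $\Z^2$.

\begin{lemma}\label{BOX}
If the box $[-Y,Y]\times[-Y',Y']$ contains two linearly independent vectors of $L_c$, then it contains at most $12YY'/N$ points of $L_c$.
\end{lemma}

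\begin{proof}
The convex hull of these points has area $V$ with $2N\le V\le4YY'$. By Pick's theorem it contains at most $2V/N+2\le3V/N$ points of $L_c$.
\end{proof}

\begin{thm}\label{INDEP}
Let $0<\eps<1$, and let $N$ be large in terms of $\eps$. For every prime $p$ and every array $\lambda$ with $0<|\lambda|\le N^{1-\eps}$,
\[ \sum\lambda_{c,n}\dia cT_n\{0,\infty\}\ne0\quad\text{in }H_1(X,\cusps;\F_p). \]
\end{thm}

\noindent
Like Parent, we look for paths in the graph of Manin symbols that avoid the support of the chain. Our paths are supplied by the continued fraction of a random real number.

\begin{proof}
Suppose that the sum is zero. Put $k=|\lambda|$, and let $m_c$ be the order at $c$. After scaling and applying a diamond operator, we may assume that $m=m_1$ is the largest order and that $\lambda_{1,m}=1$. If $m=1$ then the sum has nonzero boundary, since the cusps $\dia c0$ and $\dia c\infty$ are all distinct. So $m\ge2$.

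\smallskip
\noindent\textbf{Step 1}: \emph{A potential.} By \cite{Manin}, the relative homology is generated by symbols $[x,y]=[-x,-y]$, where $(x,y)\in(\Z/N\Z)^2$ has order $N$, subject to the relations
\[ [x,y]+[y,-x]=0,\qquad [x,y]+[y,-x-y]+[-x-y,x]=0. \]
Here $\{0,\infty\}=[0,1]$ and $\dia c[x,y]=[cx,cy]$. Merel's formula \cite{Merel94} expresses $T_n[0,1]$ as the sum of $[x,y]$ over the integer solutions of
\[ ay-bx=n,\qquad a>b\ge0,\qquad y>x\ge0, \]
omitting pairs that do not have order $N$. These solutions satisfy $a+y-1\le n$. So $y\le n$, and each pair $(x,n)$ with $0\le x<n$ arises exactly once.

Expand our sum by this formula. Let $w(x,y)$ be the coefficient of $[x,y]$, and put $W(x,y)=w(x,y)-w(y,-x)$. If $W(x,y)\ne0$, then
\begin{equation}\label{eq:support}
(x,y)\equiv c\,(x',y')\pmod N\quad\text{for some $c$ and integers $|x'|,|y'|\le m_c$.}
\end{equation}
As $w$ is a combination of the relations, we have $W(x,y)=\alpha(x,y)-\alpha(y,-x)$ for some even function $\alpha$ satisfying $\alpha(x,y)=\alpha(y,-x-y)$. This invariance gives
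\begin{equation}\label{eq:moves}
\alpha(y,-x)=\alpha(x,y-x)=\alpha(x-y,y)=\alpha(x,y)-W(x,y).
\end{equation}

\smallskip
\noindent\textbf{Step 2}: \emph{The potential is usually constant.} Let $U\subset\Z/N\Z$ consist of all $cx'$ with $|x'|\le m_c$. Then $\#U\le3k<\varphi(N)$, and $W(x,y)=0$ unless both $x$ and $y$ lie in $U$. If $x\notin U$, then by \eqref{eq:moves} the value $\alpha(x,y)$ depends only on $x$ and on $y$ modulo $\gcd(x,N)$, and it equals $\alpha(y,-x)$. Applying this to two units outside $U$, we find a single value $\alpha_0$ such that $\alpha(x,y)=\alpha_0$ whenever $x$ is a unit outside $U$.

Now let $x\notin U$ be arbitrary and put $g=\gcd(x,N)$. The class of $y$ modulo $g$ contains $\varphi(N)/\varphi(g)$ units of $\Z/N\Z$. If $g<\varphi(N)/3k$, then one of them, $y_1$, lies outside $U$, and
\[ \alpha(x,y)=\alpha(x,y_1)=\alpha(y_1,-x)=\alpha_0. \]
Put $A=U\cup\{x:\gcd(x,N)\ge\varphi(N)/3k\}$. With $\tau$ denoting the divisor function, we have shown that
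\begin{equation}\label{eq:safe}
\#A\ll k\,\tau(N)\frac{N}{\varphi(N)},\qquad\alpha(x,y)=\alpha_0\ \text{ if $x\notin A$ or $y\notin A$.}
\end{equation}

\smallskip
\noindent\textbf{Step 3}: \emph{The support is sparse at each scale.} For $Y\ge1$, consider those $c$ for which $[-Y,Y]\times[-m_c,m_c]$ contains two independent vectors of $L_c$. Let $B(Y)\subset\Z$ be the set of first coordinates of the points of $L_c$ in that box, for all such $c$. The set $B(Y)$ is symmetric and increases with $Y$. By Lemma \ref{BOX},
\begin{equation}\label{eq:B}
\#B(Y)\le12kY/N.
\end{equation}

Let $x,y$ be coprime integers of absolute value at most $Y$, not both in $B(Y)$, and suppose that \eqref{eq:support} holds. Then $(x,x')$ and $(y,y')$ are dependent, so $(x',y')$ is a nonzero integer multiple of $(x,y)$. This is impossible if $\max(|x|,|y|)>m$, and so
\begin{equation}\label{eq:outside}
W(x,y)=0\quad\text{for such $x,y$ with }\max(|x|,|y|)>m.
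\end{equation}
If $\max(|x|,|y|)=m$, it forces $c=1$ and $(x',y')=(x,y)$. By the description of $T_n[0,1]$ in Step 1, it follows that
\begin{equation}\label{eq:edge}
W(u,m)=1,\quad W(-u,m)=0\qquad\text{if }0<u<m,\ \gcd(u,m)=1,\ u\notin B(m).
\end{equation}

\smallskip
\noindent\textbf{Step 4}: \emph{Paths.} Let $0<u<m$ with $\gcd(u,m)=1$, and put $Q=N/m\ge N^\eps$. For irrational $\theta\in(0,1)$ let $s_i/t_i$ be its convergents, starting from $s_{-1}/t_{-1}=1/0$ and $s_0/t_0=0/1$. Put $z_i=s_im+t_iu$. For $i\ge0$ we have
\[ |\theta-s_i/t_i|<1/(t_it_{i+1}),\qquad 0<z_i\le2mt_i. \]
Call $u$ \emph{good} if there are $\theta$ and $j$ such that
\begin{enumerate}
\item[(i)] $Q/40\le t_j\le Q$,
\item[(ii)] $z_j$ does not lie in $A$ modulo $N$, and
\item[(iii)] $z_i\notin B(2mt_{i+1})$ for $0\le i<j$.
\end{enumerate}

Suppose that $u$ is good. Then $j\ge1$, so $u=z_0\notin B(m)$ and \eqref{eq:edge} applies. Start at the pair $(u,m)=(z_0,z_{-1})$. For $i=0,\dots,j-1$ in turn, add the coordinate $z_i$ repeatedly to the other coordinate until the latter becomes $z_{i+1}$. Each pair $(x,y)$ produced in stage $i$ is coprime, has $z_i$ as a coordinate, and satisfies $m<\max(x,y)\le2mt_{i+1}$. Hence $W(\pm x,y)=0$ by \eqref{eq:outside}. By \eqref{eq:moves} and \eqref{eq:edge}, both $\alpha(x,y)$ and $\alpha(-x,y)$ are constant along the whole path. The last pair has $z_j$ as a coordinate, so \eqref{eq:safe} gives
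\[ \alpha(u,m)=\alpha(-u,m)=\alpha_0. \]
If $u$ and $m-u$ are both good, we obtain the contradiction
\[ 1=W(u,m)=\alpha(u,m)-\alpha(u-m,m)=0. \]
It therefore suffices to show that fewer than $\varphi(m)/2$ values of $u$ fail to be good.

\smallskip
\noindent\textbf{Step 5}: \emph{Most paths succeed.} If no $j$ satisfies (i), then $t_i<Q/40$ and $t_{i+1}>Q$ for some $i$. The set of such $\theta$ has measure at most
\[ \sum_{t<Q/40}(t+1)\frac{2}{tQ}\le\frac1{10}. \]
So if $u$ is not good, then for a set of $\theta$ of measure at least $9/10$ there is a $j$ for which (i) holds but (ii) or (iii) fails. We sum these measures over $u$. Note that for given $z$ and $t$, the equation $z=sm+tu$ has at most $\gcd(t,m)$ solutions $(s,u)$ with $0<u<m$.

If (ii) fails, then $z_j$ is one of at most $2\,\#A$ integers in $[1,2N]$. These failures contribute at most
\[ \sum_{Q/40\le t\le Q}\frac2{t^2}\gcd(t,m)\cdot2\,\#A\ll\tau(m)\frac{m\,\#A}{N}. \]
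If (iii) fails at $i$, let $S$ be the power of $2$ with $t_{i+1}\le S<2t_{i+1}$. Then $z_i\in B(2mS)$ and $|\theta-s_i/t_i|<2/(t_iS)$. By \eqref{eq:B}, these failures contribute at most
\[ \sum_{S=2^\nu<2Q}\ \sum_{t\le Q}\frac4{tS}\gcd(t,m)\,\#B(2mS)\ll\tau(m)\frac{mk}{N}(\log N)^2. \]
In view of \eqref{eq:safe}, the number of $u$ that are not good is $\ll_\eps mkN^{-1+\eps/2}\le mN^{-\eps/2}$. For large $N$ this is less than $\varphi(m)/2$.
\end{proof}

\subsection{Products of Eisenstein Series with Prescribed Vanishing}\label{sec:products}

Once the length exceeds $N$, the support of the chain in \S\ref{sec:symbols} need not be sparse. To go further we construct suitable elements of $S_e$ directly.

Let $N\ge5$ be prime, and let $\|a\|$ be the distance from $a$ to $N\Z$. For $0<a<N$ put
\[ s_a=\frac12-\frac aN+\sum_{i\in\Z\setminus\{0\}}e_i(a),\qquad e_i(a)=\frac{q^{ia}}{1-q^{iN}}\in\Z[[q]]. \]
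The series $e_i(a)$ vanishes to order $ia$ if $i>0$, and to order $|i|(N-a)$ if $i<0$. The $s_a$ are Hecke's Eisenstein series of weight one on $\Gamma_1(N)$. With subscripts read modulo $N$, they satisfy $s_a|\dia c=s_{a/c}$.

\begin{thm}[Borisov--Gunnells {\cite[\S3 and Theorem 4.11]{BG}}]\label{BGTHM}
Each product $s_as_b$ is the sum of an Eisenstein series of weight two and an element of $S_e$.
\end{thm}

\noindent
In prime level, the Eisenstein eigenforms with character $\chi$ have $T_2$-eigenvalue $2+\chi(2)$ or $1+2\chi(2)$. So $\eta_2$ kills them, and
\begin{equation}\label{eq:inSe}
(s_as_b)|\eta_2\in S_e.
\end{equation}

\begin{thm}\label{ORDER}
Let $r\ge1$ and $0<\eps<1/(12r)$, and let $N$ be a prime that is large in terms of $r$ and $\eps$. Let $\cC\subset\Delta$ have at most $r$ elements, put $\cC'=\cC\cup2\cC\cup4\cC$, and let $c_0\in\cC'$. Let $M$ be an even integer with
\[ N^{1-\eps}\le M\le N^{1+\frac1{3r}-3\eps}. \]
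Then some integral combination $G$ of the products $s_as_b$ satisfies
\[ G|\dia{c_0}\in\pm q^M+q^{M+1}\Z[[q]],\qquad G|\dia c\in q^{M+1}\Z[[q]]\ \text{ for }c\in\cC'\setminus\{c_0\}. \]
\end{thm}

\noindent
The term $e_i(a)e_j(b)$ of $s_as_b$ depends on $(a,b)$ only through $ia+jb$. It is therefore killed by a difference operator in the direction $(j,-i)$. We shall kill every direction of small height except one. Products of such operators are familiar in discrete tomography \cite{HT}.

\begin{proof}
Translating $\cC$, we may assume that $c_0=1$. Put $Y=N^{1-2\eps}$ and $K=M/Y$, so that $N^\eps\le K\le N^{\frac1{3r}-\eps}$. Implied constants may depend on $r$ and $\eps$.

\smallskip
\noindent\textbf{Step 1}: \emph{A common step.} By Minkowski's theorem there is an $h_0\not\equiv0\pmod N$ with $\|h_0/c\|\le N^{1-1/r}$ for all $c\in\cC$. So for each $c\in\cC'$, the residue $8h_0/c$ is represented by a nonzero even integer $h_c$ with $|h_c|\le8N^{1-1/r}$.

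\smallskip
\noindent\textbf{Step 2}: \emph{A direction.} For $c\in\cC'\setminus\{1\}$, consider the points of $L_c$ in $[-Y,Y]^2$. If they span the plane, place their first coordinates in a set $B$. By Lemma \ref{BOX}, $\#B\ll Y^2/N=YN^{-2\eps}$. If they span a line, they are multiples of one vector $(u_c,v_c)\in L_c$ with $u_c>0$. When $u_c>1$, choose a prime divisor of $u_c$. Let $D$ be the product of the distinct primes so chosen. There are at most $3r$ of them.

Call a prime $n\in[K,2K]$ \emph{crowded} if some class modulo $n$ contains more than $Y/(K\log N)$ elements of $B$. Classes to two distinct prime moduli in this range share at most $2Y/K^2+1\le3Y/K^2$ elements of $B$. If there were $H=\lfloor K/(\log N)^3\rfloor$ crowded primes, we would have
\[ \#B\ge H\frac{Y}{K\log N}-H^2\frac{3Y}{K^2}\gg\frac{Y}{(\log N)^4}, \]
which is false. So we may fix distinct odd primes $m,n\in[K,2K]$ that are not crowded and do not divide $D$. Put $A=M/(m+n)$, so that $Y/4\le A\le Y/2$.

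\smallskip
\noindent\textbf{Step 3}: \emph{Differencing.} Define a Laurent polynomial by
\[ \Phi(x,y)=(x-1)^2(y-1)^2\prod_{(i,j)}(x^jy^{-i}-1)=\sum_{\mu,\nu}\phi_{\mu\nu}x^\mu y^\nu. \]
The product runs over the coprime pairs $(i,j)\ne(m,n)$ with $1\le i\le10K$ and $1\le|j|\le10K$. The exponents $\mu,\nu$ that occur are $O(K^3)$. Hence all the numbers $|h_c\mu|$ and $|h_c\nu|$ are at most some
\[ R\ll K^3N^{1-1/r}\le N^{1-3\eps}=o(A). \]

Let $h$ be one of the $h_c$, and let $0<a,b<N$ with $\|a\|,\|b\|>R$. Put
\[ G(a,b,h)=\sum_{\mu,\nu}\phi_{\mu\nu}\,s_{a+h\mu}\,s_{b+h\nu}. \]
All subscripts lie strictly between $0$ and $N$. The constant terms of the $s_a$ are linear in $a$ there, so they are removed by the factors $(x-1)^2$ and $(y-1)^2$. Thus
\begin{equation}\label{eq:G}
G(a,b,h)=\sum_{i,j\ne0}\Phi(q^{hi},q^{hj})\,e_i(a)e_j(b).
\end{equation}
The $(i,j)$ term equals $\sum\phi_{\mu\nu}e_i(a+h\mu)e_j(b+h\nu)$. So it lies in $\Z[[q]]$ and vanishes to order at least
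\begin{equation}\label{eq:order}
(|i|+|j|)\big(\min(\|a\|,\|b\|)-R\big).
\end{equation}
By the construction of $\Phi$, this term is zero unless $(i,j)$ is a multiple of $(m,n)$ or $\max(|i|,|j|)>10K$. In particular, every nonzero term other than $\pm(m,n)$ has $|i|+|j|\ge2(m+n)$.

Finally, $\Phi(q^{h_1m},q^{h_1n})$ is a product of factors $q^t-1$ with $t$ even and nonzero. Its lowest term is therefore $\pm q^\kappa$, where $\kappa$ is even and $|\kappa|\le(m+n)R=o(M)$.

\smallskip
\noindent\textbf{Step 4}: \emph{A base point.} The integer solutions of
\[ ma+nb=M-\kappa,\qquad 0.9A\le a,b\le1.1A, \]
form a progression with difference $(n,-m)$ and $\gg Y/K$ terms. An odd prime dividing $D$ divides $ab$ on at most two residue classes of terms. The prime $2$ does so on only one, since $a\equiv b\pmod2$. By inclusion--exclusion, $\gg Y/K$ terms have $\gcd(ab,D)=1$. As $m$ and $n$ are not crowded, at most $2Y/(K\log N)$ terms have $a\in B$ or $b\in B$. So we may fix a solution with $\gcd(ab,D)=1$ and $a,b\notin B$.

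We claim that
\begin{equation}\label{eq:far}
\|a/c\|>1.5A\ \text{ and }\ \|b/c\|>1.5A\qquad\text{for }c\in\cC'\setminus\{1\}.
\end{equation}
Suppose that $(a,a')\in L_c$ with $|a'|\le1.5A$. This point lies in $[-Y,Y]^2$. Since $a\notin B$, it is a multiple of $(u_c,v_c)$, and since $\gcd(a,D)=1$ we have $u_c=1$. Then $|v_c|\le1.5/0.9<2$, so $v_c=\pm1$ and $c=1$ in $\Delta$. The same argument applies to $b$, which proves the claim.

\smallskip
\noindent\textbf{Step 5}: \emph{Conclusion.} Take $G=G(a,b,h_1)$. In \eqref{eq:G}, the $(m,n)$ term begins with $\pm q^{\kappa+ma+nb}=\pm q^M$. The $(-m,-n)$ term has order at least $(m+n)(N-2A)>M$. By \eqref{eq:order}, every other term has order at least $2(m+n)(0.8A)>M$.

For $c\in\cC'\setminus\{1\}$ we have $G|\dia c=G(a/c,b/c,h_c)$, with $a/c$ and $b/c$ reduced modulo $N$. By \eqref{eq:order} and \eqref{eq:far}, every term of this series has order at least $(m+n)(1.4A)>M$.
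\end{proof}

\subsection{Proof of Theorem \ref{DEGEN}}

We may assume that $\eps$ is small and $N$ is large. Let $\lambda$ and $\cC$ be given by Proposition \ref{RELATION}. Let $\ell\ll\log N$ be the least prime not dividing $N$, and define $\lambda'$ by \eqref{eq:prime}. Lemma \ref{HOMOLOGY} and Theorem \ref{INDEP} give
\begin{equation}\label{eq:final}
N^{1-\eps/2}<|\lambda'|\le6\ell^2d.
\end{equation}
This proves (a).

In (b) we have $\ell=2$. Let $M$ be the largest order of $\lambda'$, attained at $c_0$. Then $M$ is divisible by $4$ and $M\le8d$. Since $|\lambda'|\le3rM$, it follows from \eqref{eq:final} that $M\ge N^{1-\eps}$.

Suppose that $M\le N^{1+\frac1{3r}-3\eps}$, and take $G$ from Theorem \ref{ORDER}. By \eqref{eq:inSe} the form $f=G|\eta_2$ lies in $S_e$. For $c\in\cC$, the coefficients of $f|\dia c$ are integral combinations of those of $G|\dia c$, $G|\dia{2c}$ and $G|\dia{4c}$, so they are integers. Proposition \ref{RELATION} now yields
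\[ 0=\lambda(f)=\lambda'(G)=\pm\lambda'_{c_0,M}\ne0, \]
a contradiction. Hence $8d\ge M>N^{1+\frac1{3r}-3\eps}$, which proves (b). \qed

\subsection{Proofs of Theorems \ref{MAIN1} and \ref{MAIN2} and Proposition \ref{LOWER}}

For $v\mid p$, let $n_v$ be the norm of $v$ and let $E_1(F_v)$ be the kernel of reduction on a minimal model. This is a pro-$p$ group. If $E$ does not have split multiplicative reduction at $v$, then its index in $E(F_v)$ is at most $4n_v$.

\begin{proof}[Proof of Theorem \ref{MAIN1}]
Let $\mathcal G=E(F)[\tors]$ and $w=w_p(F)$, or take the prime-to-$p$ part of both. In either case $n_v-1$ divides $w$.

Suppose first that the reduction at some $v\mid p$ is not split multiplicative. If $E_1(F_v)[\tors]$ has exponent $p^k>1$, then at least half of its elements have order $p^k$. These are zeros, in the maximal ideal, of the integral power series $[p^k](T)/[p^{k-1}](T)$. Its constant term is $p$, so there are at most $v(p)\le d$ such zeros. Hence
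\[ \#\mathcal G\le4n_v\cdot2d\le16wd. \]

Now suppose that the reduction is split multiplicative at every $v\mid p$. Write $\mathcal G\cong\Z/a\Z\times\Z/n\Z$ with $a\mid n$. The Weil pairing shows that $a\mid w$. Let $P\in\mathcal G$ have order $n$, let $H\subset\dia P$ be the subgroup of order $\gcd(n,w)$, and put $N=n/\#H$.

For $v\mid p$, the preimage of $\dia P$ in $F_v^\times$ has the form $\mu_t\times u^{\Z}$, with $t\mid\gcd(n,w)$ and $v(u)>0$. The preimage of $H$ is then $\mu_t\times u^{N\Z}$. Raising to the power $t$ identifies $E/H$ with $\Gm/u^{tN\Z}$, and the image of $\dia P$ with the subgroup generated by $u^t$. So the image of $P$ in $E/H$ has order $N$ and is totally degenerate at $p$. By Theorem \ref{DEGEN}(a),
\[ \#\mathcal G=an\le w^2N\ll_\eps w^2d^{1+\eps}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN2}]
Suppose that $P\in E(F)$ has prime order $N>(1+\sqrt{n_p(F)})^2$. Then $N\ne p$ and $N>4$. For $v\mid p$, the nonsingular points of the reduction form a group of order at most $(1+\sqrt{n_v})^2<N$. So $P$ has order $N$ in the component group, and this forces split multiplicative reduction. Thus $P$ is totally degenerate at $p$, and Theorem \ref{DEGEN}(b) applies.
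\end{proof}

\begin{proof}[Proof of Proposition \ref{LOWER}]
Choose a prime $N\ne p$ with $\sqrt d\le N\le3\sqrt d$. The genus $g$ of $X$ is at most $N^2/24$, so $d\ge2g$. Apply Riemann--Roch on the smooth proper model of $X$ over $\Z_{(p)}$. It gives a function $\psi\in\Q(X)$ whose only pole is at $\infty$, with expansion in $q^{-d}(1+q\Z_{(p)}[[q]])$.

By Weierstrass preparation, the solutions of $1/\psi=p$ in the Tate disc are the roots of an Eisenstein polynomial of degree $d$ over $\Z_p$. Since $\deg\psi=d$, the fiber $\psi=1/p$ is a single closed point, and its residue field $F$ has degree $d$ and is totally ramified at $p$. This point gives a curve $E'_{/F}$ containing $\mu_N$. The curve is a Tate curve above $p$, so it does not have CM. The quotient $E=E'/\mu_N$ has an $F$-rational point of order $N$.
\end{proof}

\end{document}
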